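\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Reals}{{\mathbb{R}}}
\newcommand{\Ints}{{\mathbb{Z}}}
\newcommand{\Disk}{{\mathbb{D}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\C}{{\mathcal{C}}}
\newcommand{\Data}{{\mathcal{D}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[CMV at equilibrium]{CMV at equilibrium: the infinite Ablowitz--Ladik lattice as a Poisson gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

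\begin{abstract}
We construct an inverse spectral transform for doubly infinite CMV matrices with
localized eigenvectors. It linearizes the Ablowitz--Ladik hierarchy and expresses each
solution as a ratio of convergent series of multi-soliton type. We then compute the law
of the spectral data in every generalized Gibbs ensemble with polynomial potential,
including thermal equilibrium at any temperature. It is that of two independent Dirichlet
processes and one scalar, reweighted by the reciprocal of a Fredholm determinant. The
parameter of these processes solves the thermodynamic Bethe ansatz equation.

On the way, we obtain a scattering relation for quasi-particles that has no error term,
and an infinite-volume counterpart of the Liouville--Arnold theorem.
\end{abstract}

\maketitle

\section{Introduction}

A finite integrable lattice is solved once its action and angle variables are known.
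Moser \cite{Moser} found them for the Toda lattice, and Killip and Nenciu \cite{KN} found
them for the defocusing Ablowitz--Ladik system,
\begin{equation}\label{E:AL}
-i\dot\alpha_k=\rho_k^2(\alpha_{k+1}+\alpha_{k-1}),\qquad \rho_k=\sqrt{1-|\alpha_k|^2}.
\end{equation}
In the latter case the actions are the eigenvalues of a CMV matrix, and the angles are built
from the masses of its spectral measure.

The lattice of statistical mechanics is infinite, and its initial data are random at every
site. The Lax operator then has dense point spectrum. This puts it outside classical inverse
scattering, and also outside the theory of reflectionless operators \cite{SY}. Nevertheless, it
has long been expected that such a system behaves like a gas of independent quasi-particles
that interact only through two-body phase shifts; see \cite{Zakharov,SpohnBook}. The purpose
of this paper is to show that for \eqref{E:AL} this picture is exact, and to write down the gas.

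\begin{definition}\label{D:CMV}
Given $\alpha\in\Disk^\Ints$, let
$\Xi_k=\bigl[\begin{smallmatrix}\bar\alpha_k&\rho_k\\ \rho_k&-\alpha_k\end{smallmatrix}\bigr]$
act on the span of $e_k,e_{k+1}\in\ell^2(\Ints)$. The \emph{CMV matrix} of $\alpha$ is
$\C=\mathcal{LM}$, where $\mathcal L=\bigoplus\Xi_{2k}$ and $\mathcal M=\bigoplus\Xi_{2k+1}$.
For $P>0$ and a real trigonometric polynomial $V$, the \emph{generalized Gibbs ensemble}
$\nu_{P,V}$ is the Gibbs measure on $\Disk^\Ints$ with formal density
$$
e^{-\tr V(\C)}\prod_k (1-|\alpha_k|^2)^{P-1}\,d^2\alpha_k .
$$
\end{definition}

The interaction is bounded and has finite range, so this measure exists and is unique.
Thermal equilibrium is the case where $V$ is a multiple of $\Re z$.

The spectral data will be a pair of atomic measures on the unit circle. One should think of
their atoms as the quasi-particles to the left and to the right of the origin.

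\begin{definition}\label{D:Data}
Let $\Data$ be the set of pairs $\xi=(\xi_-,\xi_+)$ of finite, purely atomic measures on $S^1$,
each with infinitely many atoms, such that
$$
\iint |z-w|^{-2}\,d\xi_+(z)\,d\xi_-(w)<\infty .
$$
The $j$th atom has position $z_j$, mass $x_j$, and sign $\eps_j=\pm1$ according as it belongs to
$\xi_+$ or $\xi_-$. A finite set $S$ of atoms has charge and weight
$$
c(S)=\sum_{j\in S}\eps_j,\qquad
\omega(S)=\prod_{j\in S}x_j\prod_{\{j,k\}\subseteq S}|z_j-z_k|^{2\eps_j\eps_k}.
$$
For $m\in\Ints$ we define
\begin{equation}\label{E:tau}
\tau_m(\xi)=\sum_{c(S)=m}\omega(S),\qquad
\alpha_{m-1}(\xi)=\frac{(-1)^{m-1}}{\tau_m(\xi)}\sum_{c(S)=m}\omega(S)\prod_{j\in S}z_j^{-\eps_j}.
\end{equation}
Lastly, for a real function $F$ on $S^1$ we write $\xi_F=(e^{-F}\xi_-,\,e^{F}\xi_+)$.
\end{definition}

We will see that these series converge and that $\tau_0$ is a Fredholm determinant.

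Two more objects enter the main result. The first is the measure $n_{P,V}=P\varrho$, where
$\varrho$ is the probability measure on $S^1$ that minimizes
$$
\int V\,d\varrho-P\iint\log|z-w|\,d\varrho\,d\varrho+\int\log\tfrac{d\varrho}{d\theta}\,d\varrho .
$$
By \cite[Proposition~2.1]{HL}, the minimizer is unique and has a bounded density, and $n=n_{P,V}$
obeys
\begin{equation}\label{E:TBA}
\log\tfrac{dn}{d\theta}(z)=-V(z)+\int\log|z-w|^2\,dn(w)+\text{const}.
\end{equation}
This is the thermodynamic Bethe ansatz equation of the model \cite{SpohnAL}. The second is the
\emph{Dirichlet process} with parameter $n$. It is obtained by normalizing the random measure
$\sum x_j\delta_{z_j}$, where $(z_j,x_j)$ is a Poisson process with intensity $e^{-x}\,dn(z)\,dx/x$.

\begin{theorem}\label{T:Main}
Let $\operatorname{Dir}$ be the law of the Dirichlet process with parameter $n_{P,V}$. The measure
\begin{equation}\label{E:Law}
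\frac{s^{P-1}\,ds\;\operatorname{Dir}(dD_-)\,\operatorname{Dir}(dD_+)}{\tau_0(sD_-,D_+)},\qquad s>0,
\end{equation}
has finite mass. Draw $\xi=(sD_-,D_+)$ from its normalization, and draw $\lambda\in S^1$ uniformly
and independently. Then $\lambda\alpha(\xi)$ has law $\nu_{P,V}$. The eigenvalues of its CMV matrix
are the atoms of $\xi$, and the solution of \eqref{E:AL} with this initial value is
$$
\alpha(t)=\lambda\,\alpha(\xi_{tF}),\qquad F(z)=2\Im z .
$$
Other trigonometric polynomials $F$ give the other flows of the hierarchy.
\end{theorem}

Thus the equilibrium solution, at all sites and all times, is an explicit function of a Poisson
process. There is no limit to take, no small parameter, and no radiation term.

We now go through the contents of the paper, and describe earlier work as it becomes relevant.

Section~\ref{s2} collects what we need about CMV matrices, mostly from \cite{KN}.

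In Section~\ref{s3} we prove that \eqref{E:tau} parameterizes all CMV matrices that are localized in
a rather weak sense. No randomness is involved. The idea of describing a solution by a point in an
infinite Grassmannian is due to Sato and to Segal and Wilson \cite{SW}. Weights of the form $\omega(S)$
are familiar from Hirota's multi-soliton formula and from determinantal point processes \cite{BO,Bufetov}.

In Section~\ref{s4} we build an invariant state $\mu_n$ from each sufficiently diffuse measure $n$ on
the circle. The basic ingredient is the infinite-dimensional Lebesgue measure of Tsilevich, Vershik, and
Yor \cite{TVY}. The invariance comes from an exact scattering relation. The closest earlier result known
to us is that of Aggarwal \cite{Aggarwal}, who placed the quasi-particles of the thermal Toda lattice at
localization centres and proved that they obey such a relation up to a controlled error. This was extended
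out of equilibrium, at small density, in \cite{AN}. Gases of solitons with prescribed scattering data are
studied in \cite{Doyon,MP}, among many other papers. In our setting it is the physical variables that are
prescribed, and the law of the scattering data has to be found. For the box-ball cellular automaton, an exact
decomposition of invariant measures into solitons was obtained in \cite{FNRW}.

Section~\ref{s5} shows that, under a mild regularity condition, the $\mu_n$ are the only ergodic localized
states preserved by the whole hierarchy. They take the place of the Liouville tori. The argument is in the
spirit of the theorems that identify invariant line processes as mixtures of Poisson processes \cite{Kallenberg}.

In Section~\ref{s6} we prove Theorem~\ref{T:Main}. The link between Gibbs ensembles and $\beta$-ensembles at high
temperature is due to Spohn; see \cite{SpohnBook,SpohnAL} and, for rigorous results on the density of states of our
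model, \cite{GM,MM}. Nakano, Trinh, and Trinh \cite{NTT} showed that the spectral measures of the corresponding
half-line Jacobi matrices are Dirichlet processes. Theorem~\ref{T:Main} can be read as the whole-line version of that
phenomenon, in a form that the dynamics preserves. A physical derivation of the Bethe ansatz for the Toda chain from
inverse scattering, and a history of that question, can be found in \cite{Brollo}.

\section{CMV matrices, finite and infinite.}\label{s2}

We write $\Pi_m$ for the projection onto the span of $\{e_k:k<m\}$, and $T$ for the shift,
$(T\alpha)_k=\alpha_{k+1}$. The letter $\lambda$ always denotes a unimodular constant.

An $N\times N$ CMV matrix has coefficients $\alpha_0,\ldots,\alpha_{N-2}\in\Disk$ and
$\alpha_{N-1}=e^{i\phi}$. Such matrices correspond bijectively to probability measures
$d\mu=\sum_{j=1}^N\mu_j\delta_{z_j}$ on $S^1$ with $N$ atoms. The matrix represents multiplication by $z$
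in $L^2(d\mu)$, in the basis obtained by orthonormalizing $1,z,z^{-1},z^2,\ldots$. In particular,
$\Ran\Pi_m$ is a power of $z$ times the space of polynomials of degree less than $m$.

Let $w_j$ be any positive multiple of $\mu_j$. For a set $I$ of indices, let $\Delta_I$ be the Vandermonde
determinant of $\{z_j:j\in I\}$, and let $w_I$ and $z_I$ be the corresponding products. Put
$D_m=\sum_{|I|=m}|\Delta_I|^2w_I$. By \cite[\S7]{KN},
\begin{equation}\label{E:Heine}
\alpha_{m-1}=\frac{(-1)^{m-1}}{D_m}\sum_{|I|=m}|\Delta_I|^2w_I\bar z_I,\qquad
\rho_{m-1}^2=\frac{D_{m+1}D_{m-1}}{D_m^2},
\end{equation}
and when $w=\mu$ one has $D_N=\prod_k\rho_k^{2(N-1-k)}$. As $D_m$ is the Gram determinant of
$1,z,\ldots,z^{m-1}$, the normalized eigenvectors $u_j$ obey
\begin{equation}\label{E:pfin}
\|\Pi_mu_j\|^2=\frac{\partial\log D_m}{\partial\log w_j}=\frac1{D_m}\sum_{|I|=m,\ j\in I}|\Delta_I|^2w_I .
\end{equation}
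We also need the Jacobian from \cite[\S8]{KN}: with $z_j=e^{i\theta_j}$,
\begin{equation}\label{E:Jac}
d\phi\prod_{k=0}^{N-2}\frac{d^2\alpha_k}{\rho_k^2}
=\text{const}\cdot\frac{d\mu_1\cdots d\mu_{N-1}}{\mu_1\cdots\mu_N}\,d\theta_1\cdots d\theta_N .
\end{equation}

The Ablowitz--Ladik hierarchy has one Hamiltonian flow for each real trigonometric polynomial $F$. By
\cite[\S\S5--6]{KN}, this flow fixes each $z_j$, sends $w_j$ to $e^{tF(z_j)}w_j$, and preserves \eqref{E:Jac}.
Away from the ends of the lattice it takes the form
\begin{equation}\label{E:Hier}
\dot\alpha_k=\rho_k^2\,X_F(\alpha_{k-r},\ldots,\alpha_{k+r}),
\end{equation}
where $X_F$ is a polynomial in its arguments and their conjugates, and $X_F(\lambda\alpha)=\lambda X_F(\alpha)$.
Equation \eqref{E:AL} corresponds to $F=2\Im z$.

Picard iteration in $\ell^\infty$ shows that \eqref{E:Hier} defines a flow $\Phi^F_t$ on $\overline\Disk{}^\Ints$.
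Suppose that we have solutions on intervals that exhaust $\Ints$, and that their initial values converge at each site.
By Arzel\`a--Ascoli and uniqueness, they then converge at each site to the corresponding orbit of $\Phi_t^F$.

Our last preliminary says that $\C$ and a single one of the projections $\Pi_m$ determine everything else.
Let $\C_m=\C$ for odd $m$, and $\C_m=\C^\dagger$ for even $m$.

\begin{lemma}\label{L:Flag}
For finite or infinite CMV matrices, $\Pi_m^\perp\C^{\pm1}\Pi_m$ has rank one and norm $\rho_{m-1}$, and
\begin{equation}\label{E:Flag}
\begin{aligned}
\Pi_{m+1}-\Pi_m&=\rho_{m-1}^{-2}\,\Pi_m^\perp\C_m\Pi_m\C_m^\dagger\Pi_m^\perp,\\
\Pi_m-\Pi_{m-1}&=\rho_{m-1}^{-2}\,\Pi_m\C_m\Pi_m^\perp\C_m^\dagger\Pi_m .
\end{aligned}
\end{equation}
Moreover, for $\alpha,\alpha'\in\Disk^\Ints$:
\begin{enumerate}
\item[(i)] No eigenvector of $\C$ lies in the range or the kernel of $\Pi_0$.
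\item[(ii)] The pairs $(\C(\alpha),\Pi_0)$ and $(\C(\alpha'),\Pi_0)$ are unitarily equivalent if and only if
$\alpha'=\lambda\alpha$ for some $\lambda$.
\item[(iii)] The pairs $(\C(T^m\alpha),\Pi_0)$ and $(\C(\alpha),\Pi_m)$ are unitarily equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
For odd $m$, the factor $\mathcal M$ commutes with $\Pi_m$. Hence
$$
\Pi_m^\perp\C\Pi_m=\rho_{m-1}|e_m\rangle\langle e_{m-1}|\mathcal M,\qquad
\Pi_m\C\Pi_m^\perp=\rho_{m-1}|e_{m-1}\rangle\langle e_m|\mathcal M .
$$
For even $m$ the same holds with $\C^\dagger$ and $\mathcal L^\dagger$ in place of $\C$ and $\mathcal M$.
This proves the first assertions.

(i) If an eigenvector lies in $\Ran\Pi_m$, then by \eqref{E:Flag} it lies in $\Ran\Pi_{m-1}$. By induction it is zero.
The kernel is treated in the same way.

(ii) By \eqref{E:Flag}, a unitary $U$ that implements the equivalence commutes with every $\Pi_m$, so it is diagonal.
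For even $k$, the entries $\C_{k,k+2}$ and $\C_{k+1,k-1}$ are positive, so the diagonal of $U$ has period two. The entries
$\C_{k,k+1}=\rho_k\bar\alpha_{k+1}$ and $\C_{k,k-1}=\rho_{k-1}\bar\alpha_k$ now give $\alpha'=\lambda\alpha$.
Conversely, the diagonal matrix with $\bar\lambda$ at even sites and $1$ at odd sites conjugates $\C(\alpha)$ to
$\C(\lambda\alpha)$.

(iii) This is clear for even $m$. An odd shift turns $\mathcal{LM}$ into $\mathcal{ML}=\mathcal M\C\mathcal M^\dagger$,
and $\mathcal M$ commutes with $\Pi_m$.
\end{proof}

\section{The inverse spectral transform.}\label{s3}

\begin{definition}
A sequence $\alpha\in\Disk^\Ints$ is \emph{localized} if $\C$ has an orthonormal basis of eigenvectors $u_j$ such that
$$
\sum_j p_j(0)\bigl(1-p_j(0)\bigr)<\infty,\qquad\text{where } p_j(m)=\|\Pi_mu_j\|^2 .
$$
\end{definition}

In other words, all but a few eigenvectors live almost entirely on one side of the origin. No rate of decay is required.

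We begin with some properties of the series \eqref{E:tau}. Given $\xi\in\Data$, let $J$ be the set of atoms of $\xi_-$,
which we call the \emph{sea}. Define a Hilbert--Schmidt operator $B:\ell^2(J)\to\ell^2(J^c)$ by
$$
B_{kj}=\frac{\sqrt{x_kx_j}}{z_k-z_j}.
$$
By Cauchy's determinant formula, the weights of the sets of charge zero are the squared moduli of the minors of $B$. Hence
\begin{equation}\label{E:Fred}
\tau_0=\det(1+B^\dagger B).
\end{equation}
For $m>0$, adjoin to $B$ the $m$ columns $(\sqrt{x_k}\,z_k^i)_{k\in J^c}$, $0\le i<m$. By the Cauchy--Vandermonde formula,
each weight of charge $m$ is the squared modulus of a minor of the enlarged matrix, which is still Hilbert--Schmidt.
Thus $\tau_m<\infty$. The case $m<0$ is symmetric.

Two operations on $\Data$ change $\alpha(\xi)$ only trivially. The first is \emph{rescaling}, $\xi\mapsto\xi_a$ with
$a\in\Reals$ a constant, which leaves $\alpha(\xi)$ and $\tau_0$ unchanged. To describe the second, put $\eta_j=\eps_j\log x_j$.
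The \emph{flip} $\xi^S$ of a finite set $S$ is obtained by reversing the signs of the atoms in $S$ and replacing every $\eta_j$ by
\begin{equation}\label{E:Flip}
\eta_j^S=\eta_j+\sum_{k\in S\setminus\{j\}}\eps_k\log|z_j-z_k|^2 .
\end{equation}
Flips commute with $\xi\mapsto\xi_F$, which adds $F(z_j)$ to $\eta_j$, and $(\xi^S)^S=\xi$. Expanding $\log\omega$ shows that
the weight of $S'$ in $\xi^S$ is $\omega(S\triangle S')/\omega(S)$. It follows that $\xi^S\in\Data$ and
\begin{equation}\label{E:FlipTau}
\tau_m(\xi^S)=\frac{\tau_{m+c(S)}(\xi)}{\omega(S)},\qquad
\alpha(\xi^S)=\lambda\,T^{c(S)}\alpha(\xi)\quad\text{for some }\lambda .
\end{equation}

\begin{theorem}\label{T:IST}
\mbox{}
\begin{enumerate}
\item[(i)] If $\xi\in\Data$, then $\alpha(\xi)$ is localized. The eigenvalues of its CMV matrix are simple, they are the
points $z_j$, and
\begin{equation}\label{E:p}
p_j(m)=\frac1{\tau_m}\sum_{c(S)=m,\ j\in J\triangle S}\omega(S).
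\end{equation}
\item[(ii)] Every localized sequence is of the form $\lambda\alpha(\xi)$ with $\xi\in\Data$.
\item[(iii)] We have $\alpha(\xi')=\lambda\alpha(\xi)$ for some $\lambda$ if and only if $\xi'$ is a rescaling of $\xi^S$
for some $S$ of charge zero.
\item[(iv)] $\Phi_t^F\alpha(\xi)=\alpha(\xi_{tF})$ for every real trigonometric polynomial $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\Lambda$ be the set of all atoms, let $Z$ be multiplication by $z_j$ on $\ell^2(\Lambda)$, and let $\Pi$ be the
projection onto the graph of $B$. We will show that
\begin{equation}\label{E:Model}
(\C(\alpha(\xi)),\Pi_0)\ \text{ is unitarily equivalent to }\ (Z,\Pi).
\end{equation}

Choose finite sets $\Lambda_N\uparrow\Lambda$ so that $J_N=J\cap\Lambda_N$ has even size $m_N$. With
$Q(z)=\prod_{j\in J_N}(z-z_j)$, define
$$
w_k=\frac{x_k}{|Q(z_k)|^2}\quad(k\in\Lambda_N\setminus J),\qquad
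w_j=\frac1{x_j|Q'(z_j)|^2}\quad(j\in J_N).
$$
Then for $S\subseteq\Lambda_N$ and $I=J_N\triangle S$,
$$
|\Delta_I|^2w_I=\omega(S)\,|\Delta_{J_N}|^2w_{J_N}.
$$
Take the finite CMV matrix with these weights, and renumber its sites so that $m_N$ becomes $0$. By \eqref{E:Heine}, its
coefficients are $\bar z_{J_N}$ times the expressions \eqref{E:tau} with the sums restricted to $S\subseteq\Lambda_N$.
Along a subsequence, they converge to $\lambda\alpha(\xi)$ for some $\lambda$. The second formula in \eqref{E:Heine} gives
\begin{equation}\label{E:rho}
1-|\alpha_{m-1}(\xi)|^2=\tau_{m+1}\tau_{m-1}/\tau_m^2>0 .
\end{equation}

Identify this finite matrix with $Z$ on $\ell^2(\Lambda_N)$ by $f\mapsto(\sqrt{w_j}f(z_j))$. Write $e^N_k$ and $\Pi_m^N$ for its
basis vectors and projections. By Lagrange interpolation, $\Ran\Pi_0^N$ is the graph over $\ell^2(J_N)$ of the matrix
$$
\sqrt{\frac{w_k}{w_j}}\;\frac{Q(z_k)}{(z_k-z_j)Q'(z_j)},
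$$
up to unimodular factors in the rows and columns. After changing the phases of the coordinates, this matrix is the restriction
of $B$ to $\Lambda_N$. Consequently $\Pi^N_0+1_{J\setminus\Lambda_N}\to\Pi$ in norm.

The projections $\Pi^N_m+1_{J\setminus\Lambda_N}$ obey \eqref{E:Flag} with $Z$ in place of $\C$. By \eqref{E:rho} and induction
on $|m|$, each of them converges in norm. Along a further subsequence, then, each $e^N_k$ converges to a vector $e_k$. The $e_k$ are
orthonormal. Their closed span $H$ reduces $Z$ and $\Pi$, and on $H$ these operators act as $\C(\lambda\alpha(\xi))$ and $\Pi_0$.

It remains to show that $H^\perp=0$. The operators $\Pi^\perp Z^{\pm1}\Pi$ are limits of rank one operators and do not vanish on $H$.
Hence they vanish on $H^\perp$, which means that $\Pi$ commutes with $Z$ there. Since $Z$ has simple pure point spectrum, a nonzero
$H^\perp$ would contain a coordinate vector lying in the graph of $B$ or in its orthogonal complement. A column or a row of $B$ would
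then vanish, which is false. This proves \eqref{E:Model}.

As $\Pi-1_J$ is Hilbert--Schmidt, $\alpha(\xi)$ is localized. Formula \eqref{E:p} is the limit of \eqref{E:pfin}.

(ii) Use the eigenvectors $u_j$ as coordinates, and let $W=\Ran\Pi_0$. With $J_0=\{j:p_j(0)>\frac12\}$,
$$
\|\Pi_0-1_{J_0}\|_\HS^2=\sum_j\min\{p_j(0),1-p_j(0)\}<\infty .
$$
Hence $1_{J_0}:W\to\ell^2(J_0)$ is Fredholm. Adding finitely many indices to $J_0$ makes this map injective. Its range then has a
complement spanned by finitely many coordinate vectors, and deleting those indices makes it bijective. Call the resulting set $J$.
Then $W$ is the graph of a Hilbert--Schmidt operator $B:\ell^2(J)\to\ell^2(J^c)$. Both $J$ and $J^c$ are infinite, because $W$ and
$W^\perp$ are infinite dimensional.

Let $Z_-$ and $Z_+$ be the restrictions of $\C$ to $\ell^2(J)$ and $\ell^2(J^c)$. Since $\Pi_0^\perp\C\Pi_0$ has rank one,
$$
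Z_+B-BZ_-=|a\rangle\langle b|\qquad\text{for some } a\in\ell^2(J^c),\ b\in\ell^2(J).
$$
If an eigenvector $f$ of $Z_-$ were orthogonal to $b$, then $(f,Bf)$ would be an eigenvector of $\C$ in $W$. If an eigenvector $g$ of
$Z_+$ were orthogonal to $a$, then $(-B^\dagger g,g)$ would be an eigenvector of $\C$ in $W^\perp$. Both are forbidden by
Lemma~\ref{L:Flag}(i). Therefore $Z_\pm$ have simple eigenvalues, and no entry of $a$ or $b$ vanishes.

Adjust the phases of the $u_j$ so that these entries are positive. Then $(z_k-z_j)B_{kj}=a_kb_j$, and so
$\xi=(\sum b_j^2\delta_{z_j},\sum a_k^2\delta_{z_k})$ belongs to $\Data$. By \eqref{E:Model} and Lemma~\ref{L:Flag}(ii),
$\alpha=\lambda\alpha(\xi)$.

(iii) One direction is \eqref{E:FlipTau}. For the other, \eqref{E:Model} shows that $\Ran\Pi_0$ is the graph of a Hilbert--Schmidt
operator over each of the two seas $J$ and $J'$. Thus $1_J-1_{J'}$ is compact, and $S=J\triangle J'$ is finite. Applying \eqref{E:Model}
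and Lemma~\ref{L:Flag}(iii) to $\xi^S$, we see that $\Ran\Pi_{c(S)}$ is also a graph over $\ell^2(J')$. Nested graphs coincide, so
$c(S)=0$. Lastly, the graph determines the products $x_kx_j$ for $j\in J'$ and $k\notin J'$, and so determines the masses up to rescaling.

(iv) Replacing $\xi$ by $\xi_{tF}$ multiplies each $w_j$ by $e^{tF(z_j)}$. Hence the truncations of $\alpha(\xi_{tF})$ solve
\eqref{E:Hier} away from the ends. Now let $N\to\infty$.
\end{proof}

We write $\xi\setminus j$ for the data with the atom $j$ deleted. If $\eps_j=+1$, then \eqref{E:p} says that
\begin{equation}\label{E:Del}
1-p_j(m)=\tau_m(\xi\setminus j)/\tau_m(\xi).
\end{equation}
If $\eps_j=-1$, the same ratio equals $p_j(m)$. Since $\tau_m$ is an affine function of $x_j$ with positive coefficients, in both cases
\begin{equation}\label{E:Logistic}
\int_0^\infty p_j(m)\bigl(1-p_j(m)\bigr)\,\frac{dx_j}{x_j}=1\qquad\text{for every }m .
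\end{equation}

\section{Poisson states.}\label{s4}

By a \emph{state} we mean a probability measure on $\Disk^\Ints$ that is invariant under $\alpha\mapsto\lambda\alpha$. It is determined
by the expectations of phase-invariant functions. We call it \emph{ergodic} if it is $T$-invariant and all events invariant under both
$T$ and phase rotations are trivial. We call it \emph{localized} if almost every $\alpha$ is.

\begin{definition}
The \emph{occupation measure} of a localized state is the measure $n$ on $S^1$ defined by
$$
\int f\,dn=\E\sum_jf(z_j)\,p_j(0)\bigl(1-p_j(0)\bigr).
$$
A finite nonzero measure $n$ is \emph{admissible} if $\iint\log^2|z-w|\,dn\,dn<\infty$.
\end{definition}

Fix an admissible $n$, and write $P=n(S^1)$. Let $G_n$ be the law of the gamma process $\zeta=\sum x_j\delta_{z_j}$, whose atoms form a
Poisson process with intensity $e^{-x}\,dn\,dx/x$. Following \cite{TVY}, put
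$$
dL_n(\zeta)=e^{\zeta(S^1)}\,dG_n(\zeta).
$$
We will use three properties of this $\sigma$-finite measure.
\begin{enumerate}
\item[(L1)] The masses $y_i=\zeta(A_i)$ of the sets in a finite partition are distributed according to
$\prod y_i^{n(A_i)-1}dy_i/\Gamma(n(A_i))$. The total mass is independent of the normalized measure, which is the Dirichlet process.
\item[(L2)] If $F\in L^1(dn)$, then the image of $L_n$ under $\zeta\mapsto e^F\zeta$ is $e^{-\int F\,dn}L_n$.
\item[(L3)] For measurable $h\geq0$,
$$
\int\sum_jh(z_j,x_j,\zeta\setminus j)\,dL_n=\iiint h(z,x,\zeta)\,dn(z)\,\frac{dx}x\,dL_n .
$$
\end{enumerate}
The first two are in \cite{TVY}. The third is Mecke's formula for the Poisson process \cite[Ch.~4]{LP}.

Let $M_n=L_n\otimes L_n$. By (L3), the measure $M=M_n$ obeys
\begin{equation}\label{E:Mecke}
\int\sum_{j:\,\eps_j=\pm1}h(z_j,x_j,\xi\setminus j)\,dM=\iiint h(z,x,\xi)\,dn(z)\,\frac{dx}x\,dM
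\end{equation}
for each of the two signs.

\begin{lemma}\label{L:Mn}
The measure $M_n$ is concentrated on $\Data$ and is invariant under $\xi\mapsto\xi_F$ for all $F\in L^1(dn)$. Moreover, for $h\geq0$,
\begin{equation}\label{E:FlipInv}
\int\sum_Sh(\xi^S,S)\,dM_n=\int\sum_Sh(\xi,S)\,dM_n .
\end{equation}
\end{lemma}

\begin{proof}
For $0<d\le2$ we have
$$
\iint\min\{1,xx'/d^2\}\,e^{-x-x'}\,\frac{dx\,dx'}{xx'}\lesssim1+\log^2d .
$$
Hence $\sum\min\{1,|B_{kj}|^2\}$ has finite mean under $G_n\otimes G_n$, and the first claim follows. The second follows from (L2),
because the factors from $\xi_+$ and $\xi_-$ cancel.

To prove \eqref{E:FlipInv}, fix the number of atoms of each sign in $S$ and iterate \eqref{E:Mecke}. The atoms of $S$ are then integrated
against $dn\,dx/x$, and the remaining atoms against $M_n$. On the remaining atoms, the flip acts as $\xi\mapsto\xi_F$ with
$F=\sum_{k\in S}\eps_k\log|\cdot-z_k|^2$. This lies in $L^1(dn)$ for almost all $z_k$, so it preserves $M_n$. On the atoms of $S$, the flip
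reverses the signs and maps $x_j$ to a constant times $1/x_j$. This preserves $dx/x$.
\end{proof}

To divide out rescalings, call $\chi:\Data\to[0,\infty)$ a \emph{gauge} if $\int\chi(\xi_a)\,da=1$ for every $\xi$. If $h$ and $M$ are
invariant under rescaling, then $\int h\chi\,dM$ does not depend on the gauge, by Fubini. We will mostly use
$$
\chi_\pm(\xi)=\xi_\pm(S^1)\,e^{-\xi_\pm(S^1)} .
$$

\begin{lemma}\label{L:Finite}
The number $Z_n=\int\chi\,\tau_0^{-1}\,dM_n$ is finite.
\end{lemma}

\begin{proof}
As $n$ has no atoms, we can cut the circle into $3K\geq6$ arcs of equal measure $\kappa<\frac13$. Let
$y^\pm_1\geq\cdots\geq y^\pm_{3K}$ be the logarithms of their $\xi_\pm$-masses, and let $v_r=y_r^++y_r^-$.

Choose the arc of largest $\xi_+$-mass, discard it and its two neighbours, and repeat. This gives $K$ pairwise non-adjacent arcs, of
which the $i$th has mass at least $\exp y^+_{3i-2}$. Do the same for $\xi_-$. In the sum for $\tau_0$, keep only those $S$ that have
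exactly one atom of the relevant sign in each of the first $r$ arcs of the two lists. Atoms of equal sign are then separated, and all
distances are at most $2$. Thus $\tau_0\gtrsim\exp\sum_{i\le r}v_{3i-2}$ for $0\le r\le K$. As $v_r$ is non-increasing, the best $r$ gives
$$
\tau_0\gtrsim\exp\Bigl(\tfrac13\sum_r\max\{v_r,0\}\Bigr).
$$

By (L1), the density of $y^\pm$ under $M_n$ is a multiple of $\exp(\kappa\sum v_r)$. After dividing by $\tau_0$, it is
$O(\exp(-\delta\sum|v_r|))$ for some $\delta>0$. The function $\sum|v_r|$ is continuous, homogeneous of degree one, and invariant under
rescaling. It vanishes only when $y^+=-y^-$. Since both sequences are non-increasing, this happens only on the line of rescalings.
The integral over the quotient by that line therefore converges.
\end{proof}

\begin{definition}
The \emph{Poisson state} $\mu_n$ is the law of $\lambda\alpha(\xi)$, where $\lambda$ is uniform and $\xi$ is drawn independently from
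$Z_n^{-1}\chi\,\tau_0^{-1}\,dM_n$.
\end{definition}

By (L1), up to rescaling this law of $\xi$ is the normalization of \eqref{E:Law}, with $n$ as the parameter of the Dirichlet processes.

\begin{theorem}[Exact scattering]\label{T:Scatt}
Draw $\xi$ as above, and fix $m$, $t$, and $F$. Choose a set $S$ of charge $m$ with probability $\omega(S)/\tau_m$, these being computed
from $\xi_{tF}$. Let $\xi'=(\xi_{tF})^S$, so that
\begin{equation}\label{E:Scatt}
\eta_j'=\eta_j+tF(z_j)+\sum_{k\in S\setminus\{j\}}\eps_k\log|z_j-z_k|^2 .
\end{equation}
Then $\alpha(\xi')=\lambda\,T^m\Phi_t^F\alpha(\xi)$ for some $\lambda$, and up to rescaling $\xi'$ has the same law as $\xi$.
In particular, $\mu_n$ is invariant under $T$ and under the hierarchy. Its occupation measure is $n$.
\end{theorem}

Here $S$ is the set of quasi-particles that cross the path from the origin to the space-time point $(m,t)$. Formula \eqref{E:Scatt}
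says that each one moves freely, apart from one phase shift for every member of $S$.

\begin{proof}
The formula for $\alpha(\xi')$ follows from \eqref{E:FlipTau} and Theorem~\ref{T:IST}(iv). By \eqref{E:FlipTau}, the probability of $S$
is $1/\tau_0(\xi')$. Let $h\geq0$ be invariant under rescaling. Lemma~\ref{L:Mn} lets us change variables from $\xi$ to $\xi'$:
$$
Z_n\,\E h(\xi')=\int\sum_{c(S)=m}\frac{h(\xi')}{\tau_0(\xi')}\,\frac{\chi(\xi)}{\tau_0(\xi)}\,dM_n(\xi)
=\int\frac{h(\xi')}{\tau_0(\xi')}\,\chi'(\xi')\,dM_n(\xi'),
$$
where
$$
\chi'(\xi')=\sum_{c(S)=-m}\frac{\chi}{\tau_0}\bigl((\xi'_{-tF})^S\bigr).
$$
By \eqref{E:FlipTau}, the values of $1/\tau_0$ in this sum add up to one. Hence $\chi'$ is a gauge, and $\E h(\xi')=\E h(\xi)$.

Now take $m=t=0$. By \eqref{E:p}, the atom $j$ has sign $+1$ in $\xi'$ with probability $1-p_j(0)$. Thus
$$
\E\sum_jf(z_j)p_j(0)(1-p_j(0))=\E\sum_{\eps_j=+1}f(z_j)p_j(0).
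$$
By \eqref{E:Del}, the right-hand side equals
$$
Z_n^{-1}\int\sum_{\eps_j=+1}f(z_j)\,p_j(0)(1-p_j(0))\,\frac{\chi_-}{\tau_0}(\xi\setminus j)\,dM_n ,
$$
which is $\int f\,dn$ by \eqref{E:Mecke} and \eqref{E:Logistic}.
\end{proof}

\section{Ablowitz--Ladik: Invariant States.}\label{s5}

In this section we prove that invariance under the hierarchy forces the Poisson structure. The precise statement is
Theorem~\ref{T:Class}. The first step is to show that \eqref{E:Mecke} characterizes $M_n$.

\begin{prop}\label{P:Unique}
Let $n$ be admissible. Suppose that a measure $M$ on $\Data$ obeys \eqref{E:Mecke} for both signs, and that
$\int\chi_\pm\tau_0^{-1}\,dM<\infty$. Then $M$ is a multiple of $M_n$.
\end{prop}

\begin{proof}
Let $U(z)=\int|z-w|^{-2}\,d\xi_-(w)$. We first show that for $M$-almost every $\xi$,
\begin{equation}\label{E:Ufin}
\int U\,d\zeta<\infty\quad\text{for $L_n$-almost every }\zeta .
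\end{equation}
For this it suffices that $\int\log(1+U)\,dn<\infty$. That integral is at most $\sum_{\eps_j=-1}\varphi(z_j,x_j)$, where
$\varphi(w,x)=\int\log(1+x|z-w|^{-2})\,dn(z)$. Adding an atom to $\xi_-$ increases $\tau_0$ and does not change $\chi_+$.
So by \eqref{E:Mecke} and admissibility, for every $K$,
$$
\int\sum_{\eps_j=-1,\ x_j\le K}\varphi(z_j,x_j)\,\frac{\chi_+}{\tau_0}\,dM\lesssim\int\!\!\int_0^K\varphi(w,x)\,\frac{dx}x\,dn(w)<\infty .
$$
As the masses of any $\xi$ are bounded, \eqref{E:Ufin} follows.

Next, disintegrate the finite measure $\chi_-\tau_0^{-1}M$ with respect to $\xi_-$. Fix a typical $\xi_-$, let $\kappa$ be the conditional
law of $\zeta=\xi_+$, and write $\tau(\zeta)=\tau_0(\xi_-,\zeta)$. By \eqref{E:Mecke}, the measure $\tau\kappa$ obeys (L3).

Given $\delta>0$, split $\zeta=\zeta'+\zeta''$, where $\zeta'$ consists of the finitely many atoms of mass greater than $\delta$.
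Iterating (L3) shows that any measure obeying it is a product of a measure in $\zeta''$ and the following measure in $\zeta'$:
$$
N_\delta=\sum_{k\geq0}\frac1{k!}\Bigl(1_{x>\delta}\,dn\,\frac{dx}x\Bigr)^{\otimes k}.
$$
Hence under $\kappa$, the conditional law of $\zeta'$ given $\zeta''$ is proportional to $N_\delta/\tau(\zeta'+\zeta'')$.

The atoms of $\zeta$ index the rows of $B$. For positive trace class operators, $\det(1+X+Y)\le\det(1+X)\,e^{\tr Y}$. So by \eqref{E:Fred},
$$
\tau(\zeta')\le\tau(\zeta'+\zeta'')\le e^{b}\,\tau(\zeta'),\qquad b=\int U\,d\zeta'' .
$$
It follows that $N_\delta/\tau$ has finite mass. Call its normalization $R_\delta$. The conditional law of $\zeta'$ then has a density
between $e^{-b}$ and $e^b$ with respect to $R_\delta$. As $\delta\to0$, we have $b\to0$ almost surely. Therefore the total variation distance
between $R_\delta$ and the law of $\zeta'$ tends to zero. Since $R_\delta$ does not depend on $\kappa$, there is at most one probability measure
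$\kappa$ for which $\int U\,d\zeta<\infty$ almost surely and $\tau\kappa$ obeys (L3).

On the other hand, $L_n/\tau$ has finite mass. Indeed, $\tau(\zeta)\geq\tau(\zeta')$, and the factor of $L_n$ in the variable $\zeta''$ is a
finite measure. By \eqref{E:Ufin} and (L3), the normalization of $L_n/\tau$ has both of the properties just listed, so it equals $\kappa$.

We have shown that $M$ is the product of some $\sigma$-finite measure in $\xi_-$ with $L_n$ in $\xi_+$. By symmetry, it is also the product of
$L_n$ in $\xi_-$ with some measure in $\xi_+$. Hence it is a multiple of $L_n\otimes L_n$.
\end{proof}

Now let $\mu$ be any localized state. We lift it to $\Data$ by counting every representation of $\alpha$:
$$
\int h\,dM^\mu=\E_\mu\sum_{c(S)=0}\int_\Reals h\bigl((\xi^S)_a\bigr)\,da,\qquad\text{where }\alpha=\lambda\alpha(\xi).
$$
By Theorem~\ref{T:IST}(iii), the choice of $\xi$ does not matter. It can be made measurably by the Lusin--Novikov theorem, since the map from
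$\{\xi:\xi_+(S^1)=1\}$ to sequences modulo phase is Borel and countable-to-one.

By \eqref{E:FlipTau}, $\chi\tau_0^{-1}M^\mu$ is a probability measure for every gauge. Under it, $\alpha(\xi)$ has law $\mu$ up to a phase.
By \eqref{E:p}, given $\alpha$, the atom $j$ lies in the sea with probability $p_j(0)$. In particular, if $M^\mu$ is a multiple of $M_n$, then
$\mu=\mu_n$.

The hierarchy moves all the quasi-particles together. Because the eigenvalues are distinct, it can also move them one at a time.

\begin{lemma}\label{L:Single}
Suppose that $\mu$ is invariant under the hierarchy. Then for $h\geq0$, the integral $\int\sum_jh(\xi,z_j)\,dM^\mu$ is unchanged if, in the
$j$th term, $\eta_j$ is replaced by $\eta_j+t$.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:IST}, $M^\mu$ is invariant under $\xi\mapsto\xi_F$ for every real trigonometric polynomial $F$.

For each $i$, partition the circle into arcs $A$ of length at most $1/i$. For each arc choose such a polynomial $F_A$, with $|F_A|\le|t|+1$,
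that is within $1/i$ of $t$ on $A$ and within $1/i$ of $0$ at distance more than $1/i$ from $A$. Then
$$
\int\sum_jh(\xi,z_j)\,dM^\mu=\int\sum_A\sum_{z_j\in A}h(\xi_{F_A},z_j)\,dM^\mu .
$$
As $i\to\infty$, the polynomial attached to the arc containing $z_j$ converges boundedly and pointwise to $t\,1_{\{z_j\}}$.

Take $h=uh_0$, where $u\geq0$ is bounded and continuous for the weak topology, and
$$
h_0(\xi,z_j)=\frac{\chi_-(\xi)}{\tau_0(\xi)}\cdot\frac{x_j}{\xi_+(S^1)+\xi_-(S^1)} .
$$
By dominated convergence in \eqref{E:tau}, $h(\xi_{F_A},z_j)$ converges to the value of $h$ with $\eta_j$ replaced by $\eta_j+t$. By Fatou's lemma,
this replacement does not increase the integral.

This is an inequality between two finite measures, tested against continuous functions $u$, so it extends to all Borel $u\geq0$. As $h_0>0$, it holds
for all $h\geq0$. Applying it with $-t$ gives equality.
\end{proof}

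\begin{theorem}\label{T:Class}
Let $n$ be admissible. Then $\mu_n$ is the only ergodic localized state that is invariant under the hierarchy and has occupation measure $n$.
Moreover, every event invariant under the hierarchy and under phase rotations has $\mu_n$-probability zero or one.
\end{theorem}

\begin{proof}
Let $\mu$ be a state as described, and write $M=M^\mu$. By Proposition~\ref{P:Unique}, it suffices to prove \eqref{E:Mecke}. We treat the sign $+$.
For the other sign, one exchanges $p_j$ with $1-p_j$, $\chi_-$ with $\chi_+$, and $m$ with $-m$.

The left-hand side of \eqref{E:Mecke} defines a measure in $(z,x,\xi)$. By Lemma~\ref{L:Single}, it is invariant under dilations of $x$. It is therefore
the product of $dx/x$ and a measure $Q$ in $(z,\xi)$, and we must show that $Q=n\otimes M$.

Let $f\geq0$ be continuous on $S^1$, and let $u$ be bounded and weakly continuous on $\Data$. Write $\E$ for expectation under $\chi_-\tau_0^{-1}M$, and put
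$$
k_j(m)=f(z_j)\,p_j(m)\bigl(1-p_j(m)\bigr),\qquad Y_m=\sum_jk_j(m),\qquad Y_m^+=\sum_{\eps_j=+1}k_j(m).
$$
By \eqref{E:Logistic} and \eqref{E:Del}, for every $m$,
\begin{equation}\label{E:Q}
\int f(z)\,u(\xi)\,\frac{\chi_-}{\tau_0}(\xi)\,dQ=\E\sum_{\eps_j=+1}\frac{k_j(m)}{1-p_j(0)}\,u(\xi\setminus j).
\end{equation}
We will evaluate the right-hand side by sending $m\to\infty$.

By Lemma~\ref{L:Flag}(iii), $Y_m$ is a stationary ergodic sequence with mean $\int f\,dn$. Thus it is uniformly integrable, and its Ces\`aro means converge to
$\int f\,dn$ in $L^1$. Also $p_j(m)\uparrow1$ for each $j$.

Since $\Pi_0-1_J$ is Hilbert--Schmidt, $\sum_{j\in J}(1-p_j(0))$ is finite. Hence $Y_m-Y_m^+\to0$ almost surely, and so in $L^1$.

Let $W_m$ be the sum in \eqref{E:Q} with $u=1$. Clearly $W_m\geq Y_m^+$. Given $\alpha$, the event $\eps_j=+1$ has probability $1-p_j(0)$, so $\E W_m=\E Y_m$.
Therefore $\E|W_m-Y_m^+|\to0$, and we may drop the denominators in \eqref{E:Q}.

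For any $\delta>0$, only finitely many $j$ have $|u(\xi\setminus j)-u(\xi)|>\delta$, and $k_j(m)\to0$ for each of them. By uniform integrability, we may also replace
$u(\xi\setminus j)$ by $u(\xi)$.

Thus \eqref{E:Q} equals $\E[u\,Y_m]+o(1)$. Averaging over $m$ gives the value $\E[u]\int f\,dn$. Hence $Q=n\otimes M$, and $\mu=\mu_n$.

Next we show that $\mu_n$ is ergodic. Let $g\geq1$ be a continuous phase-invariant function of finitely many coordinates in $\overline\Disk$. Let $g_+(\xi)$ and $g_-(\xi)$
be the upper Ces\`aro limits of $g(T^m\alpha(\xi))$ as $m\to+\infty$ and $m\to-\infty$. By Birkhoff's theorem, they agree $M_n$-almost everywhere. If $\eps_j=+1$, then
\eqref{E:tau} and \eqref{E:p} give
$$
|\alpha_{m-1}(\xi)-\alpha_{m-1}(\xi\setminus j)|\le2p_j(m)\to0\qquad\text{as }m\to-\infty .
$$
Thus $g_-(\xi\setminus j)=g_-(\xi)$. Similarly, $g_+$ is unaffected by deleting an atom of $\xi_-$. Consequently $g_-M_n=g_+M_n$ obeys \eqref{E:Mecke} for both signs.
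By Proposition~\ref{P:Unique}, $g_\pm$ is constant, which proves ergodicity.

Lastly, let $\mu$ be $\mu_n$ conditioned on an invariant event of positive probability. Besides invariance under the hierarchy, the first part of the proof used only the
uniform integrability of $Y_m$ and the $L^1$ convergence of its Ces\`aro means. Both are inherited from $\mu_n$. Hence $\mu=\mu_n$, and the event has probability one.
\end{proof}

\section{Ablowitz--Ladik: Gibbs States.}\label{s6}

To prove Theorem~\ref{T:Main}, we must check that $\nu=\nu_{P,V}$ satisfies the hypotheses of Theorem~\ref{T:Class}, and we must find its occupation measure.

We use the standard theory of one-dimensional Gibbs measures with a bounded interaction of finite range \cite{Georgii}. The measure $\nu$ is an ergodic state. Moreover, the
Gibbs distribution in $[-L,L]$ converges locally to $\nu$ as $L\to\infty$, uniformly in the boundary condition.

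Everything else will be read off from the matrix model for the circular $\beta$-ensemble \cite{KN04}. Give $N\times N$ CMV matrices the probability law proportional to
$$
e^{-\tr V(\C)}\prod_{k=0}^{N-2}\rho_k^{2P(N-1-k)/N}\,\frac{d^2\alpha_k}{\rho_k^2}\;d\phi ,
$$
and write $\E_N$ for its expectation. The product of the powers of $\rho_k$ in the numerator is $D_N^{P/N}$. By \eqref{E:Jac}, the eigenvalues therefore have density proportional to
$$
\prod_{j<k}|z_j-z_k|^{2P/N}\prod_je^{-V(z_j)} .
$$
The weights are independent of the eigenvalues, and can be realized as $\mu_j=w_j/\sum w_k$, where the $w_j$ are independent gamma variables of shape $P/N$. By
\cite[Theorem~1.1]{HL}, the empirical measure $\varrho_N$ of the eigenvalues converges in probability to $\varrho=n_{P,V}/P$.

Choose even integers $m_N\to\infty$ with $m_N/N\to0$. Near the site $m_N$, the exponent $P(N-1-k)/N$ tends to $P$. Condition on the coefficients outside
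$[m_N-L,m_N+L]$, and send first $N$ and then $L$ to infinity. For each fixed $r$ and each continuous function $g$ of finitely many coordinates, this gives
\begin{equation}\label{E:Local}
\E_N\bigl[g(T^{m_N}\alpha)\,\big|\,\alpha_0,\ldots,\alpha_r\bigr]\to\int g\,d\nu\qquad\text{uniformly.}
\end{equation}

\begin{lemma}\label{L:Inv}
The state $\nu$ is invariant under the hierarchy.
\end{lemma}

\begin{proof}
The finite flow preserves \eqref{E:Jac} and the eigenvalues, so only the factor $\prod\mu_j^{P/N}$ in the density changes. Hence
$\E_Ng(T^{m_N}\alpha(-t))=\E_N[g(T^{m_N}\alpha)R]$, where
$$
R=\exp\Bigl(tP\int F\,d\varrho_N\Bigr)\Bigl(\int e^{tF}\,d\mu\Bigr)^{-P},\qquad\E_NR=1 .
$$
Both factors of $R$ are bounded, and the first converges in probability to a constant. The second can be approximated uniformly by functions of finitely many moments of $d\mu$,
that is, of $\alpha_0,\ldots,\alpha_r$. By \eqref{E:Local}, $\E_N[g(T^{m_N}\alpha)R]\to\int g\,d\nu$. On the other hand, the finite flows converge to the infinite one, as noted in
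Section~\ref{s2}. Hence $\E_Ng(T^{m_N}\alpha(-t))\to\int g\circ\Phi^F_{-t}\,d\nu$.
\end{proof}

Localization follows from a single integration by parts in the angle variables.

\begin{lemma}\label{L:Loc}
The state $\nu$ is localized, and its occupation measure satisfies $n\le n_{P,V}$.
\end{lemma}

\begin{proof}
In the finite model, let $\Pi=\Pi_{m_N}$ and $p_j=\|\Pi u_j\|^2$. By \eqref{E:pfin}, the derivative of $p_j$ with respect to $y_j=\log w_j$ is $p_j(1-p_j)$. The density of $y_j$ is
proportional to $\exp(\frac PNy-e^y)$. Thus for $f\geq0$,
\begin{equation}\label{E:Ward}
\E_N\sum_jf(z_j)p_j(1-p_j)=\E_N\sum_jf(z_j)p_j\bigl(w_j-\tfrac PN\bigr)\le P\,\E_N\!\int f\,d\varrho_N .
\end{equation}

To pass to the limit, we express this through local quantities. Write $\Pi_{jk}=\langle u_j|\Pi u_k\rangle$, so that $\sum_{k\neq j}|\Pi_{jk}|^2=p_j(1-p_j)$. For a trigonometric
polynomial $g$,
\begin{equation}\label{E:Comm}
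\|[\Pi,g(\C)]\|_\HS^2=\sum_{j\neq k}|g(z_j)-g(z_k)|^2\,|\Pi_{jk}|^2 ,
\end{equation}
and the left-hand side is a continuous function of finitely many coefficients near $m_N$. Take $g=z^l$, and use \eqref{E:Ward} and \eqref{E:Local}. Together with
Lemma~\ref{L:Flag}(iii), this gives
$$
\E_\nu\|[\Pi_m,\C^l]\|_\HS^2\le4P\qquad\text{for all }l,m\in\Ints .
$$
The entry $(k,i)$ of $\C^l$ contributes to this commutator for exactly $|k-i|$ values of $m$. As the law of $\C$ is invariant under shifts by two,
$$
\E_\nu\sum_{i=0}^1\sum_k|k-i|\,|\langle e_k|\C^le_i\rangle|^2=\E_\nu\sum_{m=0}^1\|[\Pi_m,\C^l]\|_\HS^2\le8P .
$$
If the spectral measure of $e_i$ had a continuous part, then by Wiener's theorem the Ces\`aro means in $l$ of the inner sum would diverge. By Fatou's lemma, this has probability zero.
Hence $\C$ almost surely has pure point spectrum. Its eigenvalues are simple, since the Wronskian of two square summable solutions is constant and therefore zero.

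Now let $f\geq0$ be a trigonometric polynomial. Average \eqref{E:Comm} over $g=z^lf$, with weights $L^{-1}(1-|l|/L)$ for $|l|<L$. The result is
$$
A_L=\sum_{j\neq k}\bigl[f(z_j)^2+f(z_k)^2-2f(z_j)f(z_k)K_L(z_j\bar z_k)\bigr]\,|\Pi_{jk}|^2 ,
$$
where $K_L$ is the Fej\'er kernel, normalized by $K_L(1)=1$. As $K_L\geq0$, we have $A_L\le2\sum f(z_j)^2p_j(1-p_j)$. By \eqref{E:Ward} and \eqref{E:Local},
$$
\E_\nu A_L\le2\int f^2\,dn_{P,V}.
$$
The same formula for $A_L$ holds for the infinite matrix, with $\Pi=\Pi_0$. Its terms are non-negative, and $K_L(z)\to0$ for $z\neq1$. Fatou's lemma gives
$$
\E_\nu\sum_jf(z_j)^2\,p_j(0)\bigl(1-p_j(0)\bigr)\le\int f^2\,dn_{P,V}.
$$
Taking $f=1$ shows that $\nu$ is localized. General $f$ give $n\le n_{P,V}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
The occupation measure $n$ of $\nu$ is nonzero by Lemma~\ref{L:Flag}(i), and it has a bounded density by Lemma~\ref{L:Loc}. Hence it is admissible, and Theorem~\ref{T:Class} gives
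$\nu=\mu_n$.

To see that $n=n_{P,V}$, it suffices to show that $P'=n(S^1)$ is at least $P$. We do this by comparing two estimates for the probability that $\rho_{-1}$ is small. From the Gibbs property,
$$
\nu(\rho_{-1}^2\le\delta)\lesssim\delta^{P}.
$$
In $\mu_n$, we may rescale the data to $\xi=(\sqrt s\,D_-,\sqrt s\,D_+)$, where $s$ has weight $s^{P'-1}\,ds/\tau_0(\xi)$. Choose $K$ so that, with positive probability, $\tau_0$ and $\tau_{\pm1}$ of
$(D_-,D_+)$ are all at most $K$. On this event and for $s\le1$, we have $1\le\tau_0(\xi)\le K$ and $\tau_{\pm1}(\xi)\le K\sqrt s$. By \eqref{E:rho}, $\rho_{-1}^2\le K^2s$. Thus for small $\delta$,
$$
\mu_n(\rho_{-1}^2\le\delta)\gtrsim\delta^{P'} .
$$
Letting $\delta\to0$ gives $P'\geq P$.

Therefore $\nu_{P,V}=\mu_n$ with $n=n_{P,V}$. The finiteness of \eqref{E:Law} is Lemma~\ref{L:Finite}, and the statements about eigenvalues and flows are parts (i) and (iv) of
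Theorem~\ref{T:IST}.
\end{proof}

\begin{remark}
When $V=0$, the measure $n_{P,V}$ is uniform. Theorem~\ref{T:Main} then says that the ratios \eqref{E:tau}, multiplied by a uniform phase, are independent and have density
$\frac P\pi(1-|\alpha|^2)^{P-1}$. We do not know how to see this directly from the series.

Note also that Theorem~\ref{T:Class} assumes invariance under the whole hierarchy. We have not considered states that are invariant under \eqref{E:AL} alone, nor the Toda lattice,
whose Lax operator is unbounded in equilibrium.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Aggarwal} A.~Aggarwal, \emph{Asymptotic scattering relation for the Toda lattice.} Preprint, 2025.

\bibitem{AN} A.~Aggarwal and M.~Nicoletti, \emph{Hydrodynamic limit of the Toda lattice.} arXiv:2611.23805.

\bibitem{BO} A.~Borodin and G.~Olshanski, \emph{Distributions on partitions, point processes, and the hypergeometric kernel.} Comm. Math. Phys. \textbf{211} (2000).

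\bibitem{Brollo} A.~Brollo, \emph{Thermodynamic Bethe Ansatz for the Toda chain from inverse scattering transform.} arXiv:2611.03857.

\bibitem{Bufetov} A.~I.~Bufetov, \emph{Quasi-symmetries of determinantal point processes.} Ann. Probab. \textbf{46} (2018).

\bibitem{Doyon} B.~Doyon, \emph{Where solitons are in a KdV soliton gas.} arXiv:2605.18093.

\bibitem{FNRW} P.~A.~Ferrari, C.~Nguyen, L.~T.~Rolla, and M.~Wang, \emph{Soliton decomposition of the box-ball system.} Forum Math. Sigma \textbf{9} (2021).

\bibitem{Georgii} H.-O.~Georgii, \emph{Gibbs Measures and Phase Transitions.} De Gruyter, 1988.

\bibitem{GM} T.~Grava and G.~Mazzuca, \emph{Generalized Gibbs ensemble of the Ablowitz--Ladik lattice, circular $\beta$-ensemble and double confluent Heun equation.} arXiv:2107.02303.

\bibitem{HL} A.~Hardy and G.~Lambert, \emph{CLT for circular beta-ensembles at high temperature.} J. Funct. Anal. \textbf{280} (2021); arXiv:1909.01142.

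\bibitem{Kallenberg} O.~Kallenberg, \emph{On the structure of stationary flat processes.} Z. Wahrsch. Verw. Gebiete \textbf{37} (1976).

\bibitem{KN04} R.~Killip and I.~Nenciu, \emph{Matrix models for circular ensembles.} Int. Math. Res. Not. (2004), no.~50.

\bibitem{KN} R.~Killip and I.~Nenciu, \emph{CMV: the unitary analogue of Jacobi matrices.} Comm. Pure Appl. Math. \textbf{60} (2007).

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process.} Cambridge University Press, 2018.

\bibitem{MM} G.~Mazzuca and R.~Memin, \emph{Large deviations for Ablowitz--Ladik lattice, and the Schur flow.} arXiv:2201.03429.

\bibitem{MP} G.~Mazzuca and M.~Piorkowski, \emph{Global asymptotics of a Toda soliton condensate with random scattering data.} arXiv:2611.12748.

\bibitem{Moser} J.~Moser, \emph{Finitely many mass points on the line under the influence of an exponential potential---an integrable system.} Lecture Notes in Phys. \textbf{38}, Springer, 1975.

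\bibitem{NTT} F.~Nakano, H.~D.~Trinh, and K.~D.~Trinh, \emph{The spectral measures of random Jacobi matrices related to beta ensembles at high temperature and Dirichlet processes.} arXiv:2601.13674.

\bibitem{SW} G.~Segal and G.~Wilson, \emph{Loop groups and equations of KdV type.} Publ. Math. IH\'ES \textbf{61} (1985).

\bibitem{SY} M.~Sodin and P.~Yuditskii, \emph{Almost periodic Jacobi matrices with homogeneous spectrum, infinite-dimensional Jacobi inversion, and Hardy spaces of character-automorphic functions.} J. Geom. Anal. \textbf{7} (1997).

\bibitem{SpohnAL} H.~Spohn, \emph{Hydrodynamic equations for the Ablowitz--Ladik discretization of the nonlinear Schr\"odinger equation.} J. Math. Phys. \textbf{63} (2022).

\bibitem{SpohnBook} H.~Spohn, \emph{Hydrodynamic Scales of Integrable Many-Body Systems.} World Scientific, 2024.

\bibitem{TVY} N.~Tsilevich, A.~Vershik, and M.~Yor, \emph{An infinite-dimensional analogue of the Lebesgue measure and distinguished properties of the gamma process.} J. Funct. Anal. \textbf{185} (2001).

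\bibitem{Zakharov} V.~E.~Zakharov, \emph{Kinetic equation for solitons.} Sov. Phys. JETP \textbf{33} (1971).

\end{thebibliography}

\end{document}
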